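# Fully dynamic shortest paths need exponential stretch

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fully dynamic distance oracles with $n^\varepsilon$ time per operation have stretch exponential in $1/\varepsilon$, while the known conditional lower bounds are only linear in $1/\varepsilon$. We give three reductions and one algorithm. For combinatorial algorithms, under the Boolean matrix multiplication hypothesis, stretch below $3^k$ requires time $n^{1/(2k)-o(1)}$. This holds offline, for one fixed pair of vertices, in graphs of maximum degree three. For arbitrary algorithms, any polynomial hardness of matrix-vector data structures makes every constant stretch polynomially hard. If that hardness holds for batches of independent random instances, stretch $2^{\Omega(1/\varepsilon)}$ is again necessary. Finally, we give a deterministic offline algorithm with matching stretch $2^{O(1/\varepsilon)}$.

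## 1. Introduction

Haeupler and Paramonov [HP26] maintain routes of polylogarithmic length and congestion, at polylogarithmic cost per update, in a graph that remains an expander. Expander routing is a building block for algorithms on general graphs. On general graphs, all known fully dynamic algorithms lose a superpolylogarithmic factor in route length or in running time. We show, under the hypotheses stated below, that this loss is necessary even for a single demand.

**The problem.** An undirected $n$-vertex graph with fixed vertices $s,t$ undergoes edge insertions and deletions. An algorithm has *stretch* $\alpha$ if, on every fixed sequence of operations, each query returns a value in $[\operatorname{dist}(s,t),\,\alpha\operatorname{dist}(s,t)]$ with probability at least $2/3$. In our lower bounds the graphs are unweighted. Time bounds may be expected and amortized, and we allow polynomial space and an additive $\operatorname{poly}(n)$ term for preprocessing.

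### 1.1 Previous results

The following stretch bounds were known for time $n^{\varepsilon}$ per edge or operation.

| Setting | Stretch | Source |
|---|---|---|
| Static | $O(1/\varepsilon)$ | [TZ05] |
| Deletions only, amortized | $O(1/\varepsilon)$ | [Che18] |
| Fully dynamic, offline | $(1/\varepsilon)^{O(1/\varepsilon)}$ | [CGHPS20] |
| Fully dynamic, randomized | $(1/\varepsilon)^{O(1/\varepsilon)}$ | [FGNS23] |
| Fully dynamic, deterministic | $2^{\operatorname{poly}(1/\varepsilon)}$ | [HLS24] |

With insertions only, stretch and amortized time can both be polylogarithmic [FNP23]. In the fully dynamic setting both can be $n^{o(1)}$ [KMP24, HLS24]. Haeupler, Long and Saranurak [HLS24] describe stretch $2\kappa-1$, with update time $O(n^{1/\kappa})$ and query time $n^{o(1)}$, as an overarching goal of the area.

Stretch below 3 is hard under the online matrix-vector (OMv) hypothesis [HKNS15]. For larger stretch, the best lower bound was $\Omega(1/\varepsilon)$ [ABKZ22, ABF23, JX23]. That bound is compatible with the goal above, and with polylogarithmic stretch in polylogarithmic time. It was also derived from the 3SUM and APSP hypotheses, which have since been refuted [AV26].

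### 1.2 Combinatorial algorithms

The Boolean matrix multiplication (BMM) hypothesis says that no combinatorial algorithm detects triangles in $N$-vertex graphs in time $O(N^{3-\eta})$ with $\eta>0$; see [AV14]. The informal word "combinatorial" excludes fast matrix multiplication. All the algorithms in the table are combinatorial.

**Theorem 1.** *Fix $k\ge1$ and $\alpha<3^k$. Suppose an algorithm has stretch $\alpha$, update time $O(n^u)$ and query time $O(n^q)$, where*
$$\max(u,q)+(2k-1)u<1 .$$
*Then a combinatorial reduction to this algorithm detects triangles in time $O(N^{3-\eta})$ for some $\eta>0$. This holds even if the algorithm is offline and handles only graphs of maximum degree three. It also holds for insertion-only or deletion-only algorithms with worst-case time bounds.*

Under BMM, time $n^\varepsilon$ therefore forces stretch $2^{\Omega(1/\varepsilon)}$, and the goal above is combinatorially unattainable for every $\kappa\ge7$.

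**Corollary 2.** *Let $\alpha(n)$ and $W(n)$ be nondecreasing. An algorithm with stretch $\alpha(n)$ and time $W(n)$ per operation yields, by a combinatorial reduction, triangle detection in time*
$$N^{3-\Omega(1/\log 2\alpha(N))}\,W(N)\operatorname{polylog}N .$$

Polylogarithmic $\alpha$ and $W$ would give time $N^{3-\Omega(1/\log\log N)}$. Bounds $\alpha,W\le 2^{o(\sqrt{\log n})}$ would give $N^3/2^{\omega(\sqrt{\log N})}$. For comparison, the combinatorial algorithm of [AFKLM24] takes time $N^3/2^{\Omega(\log^{1/7}N)}$.

### 1.3 Arbitrary algorithms

Several hypotheses asserting that a particular exponent is optimal have recently failed [AV26, Fis26]. We therefore assume only that *some* polynomial overhead is necessary.

A *query* to a Boolean $h\times h$ matrix $M$ is a pair $(U,V)$ of a set of rows and a set of columns. A *witness* is a one-entry in $U\times V$. A *yes-query* has a witness, and a *no-query* has none. A *data structure* is a word-RAM program with $O(\log h)$-bit words and an initial memory, which may depend arbitrarily on the matrices.

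**Hypothesis A($\delta$).** For every constant $C$ and all large $h$, some $h\times h$ matrix has no data structure of size $h^C$ that decides queries, with error at most $1/3$, in time $h^{1+\delta}$.

Asserting A($\delta$) for all $\delta<1$ is a non-uniform form of OMv. We need it for just one $\delta>0$.

**Theorem 3.** *Assume A($\delta$), and fix $k\ge1$ and $\alpha<3^k$. No online algorithm has stretch $\alpha$ and time $O(n^\varepsilon)$ per operation with $\varepsilon<1/\big((1+2/\delta)^k-1\big)$.*

The exponential bound needs an average-case batch version. A *planted distribution* with parameters $h,m,c$ consists of:

- a random $h\times h$ matrix $M$ with exactly $m\ge1$ ones;
- a distribution $\mathrm{No}(M)$ on no-queries;
- a distribution $\mathrm{Yes}(M)$ on yes-queries with a designated witness, which is uniformly distributed over the ones of $M$.

All its queries satisfy $|U|,|V|\le c$.

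**Hypothesis B($\delta$).** There is a family of planted distributions such that, for every constant $C$ and infinitely many $h$, the following task is impossible for all $R\le h^C$. Draw independent matrices $M_1,\dots,M_R$ and build a data structure of size $h^C$. For each $i$, an independent fair coin decides whether a query is drawn from $\mathrm{Yes}(M_i)$ or $\mathrm{No}(M_i)$. Given the queries without witnesses, run in expected time $Rch^\delta$ and guess at least $(\frac12+h^{-\delta})R$ of the coins in expectation.

A natural candidate is a uniformly random matrix with $m=h^{4/3}$ ones, queried on random sets of size $c=h^{1/3}$ with one planted witness or none. The obvious algorithm takes time $ch^{1/3}$ per query. Also, deciding such batches in the worst case, with $c=h$, $\delta<1$ and polynomial preprocessing, would refute OMv: cut the OMv matrix into blocks.

**Theorem 4.** *Assume B($\delta$) for some $\delta\in(0,1]$, and fix $k$ and $\alpha<\frac12(3/2)^k$. No online algorithm has stretch $\alpha$ and time $O(n^{\delta/(130k)})$ per operation. Thus time $n^\varepsilon$ forces stretch $2^{\Omega(\delta/\varepsilon)}$.*

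### 1.4 A matching offline algorithm

**Theorem 5.** *Suppose $T$ insertions, deletions and distance queries between arbitrary pairs are given in advance, for an initially empty undirected graph with positive weights. For every integer $1\le k\le\sqrt{\log_2T}$, a deterministic combinatorial algorithm answers all queries with stretch $5^k$ in time $T^{1+3/k}\,2^{O(k)}\operatorname{polylog}T$.*

Longer sequences can be cut into pieces of length $n^2$, each starting with the insertion of the current graph. Under BMM, the optimal offline combinatorial stretch for time $n^\varepsilon$ is therefore $2^{\Theta(1/\varepsilon)}$. The largest permitted $k$ gives stretch and time per operation $2^{O(\sqrt{\log n})}$, which meets the threshold in Corollary 2.

**What remains open.** Hypothesis B is introduced here, and we do not derive it from worst-case OMv. For online algorithms, a factor $\log(1/\varepsilon)$ in the exponent of the stretch separates our lower bounds from [FGNS23].

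**Method and credit.** The standard reduction to dynamic distances uses a bipartite graph in which a yes-instance needs one edge and a no-instance needs three [AV14, HKNS15]. We recursively replace each edge by another such graph. Recursive substitution is a classical way to amplify gaps [KMR97]. The new point is to run the levels at different speeds. Inner copies are numerous but change rarely, so all levels cost about the same.

Section 2 also uses overlapping windows of variables, as in [LVW18]. Section 4 uses random paths in butterflies, in the spirit of [VB81]. Section 5 combines divide and conquer over time [Epp94, CGHPS20] with landmark hierarchies [TZ05, TZ06, RTZ05]. Notation is local to each section.

## 2. The reduction from triangle detection

### 2.1 The construction

Fix integers $a\ge b\ge1$ and let $L=2k+1$. Put $X_1=\{0,1\}^a$ and $X_2=\dots=X_L=\{0,1\}^b$, and let $X=\prod_iX_i$.

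First consider a tripartite graph with parts $V_g=\prod_{i\equiv g\ (\mathrm{mod}\ 3)}X_i$ for $g=0,1,2$. A word $x\in X$ specifies one vertex in each part. Let $\Phi_i(x)$ say that the two specified vertices outside part $i\bmod 3$ are adjacent. Then:

- $\Phi_i(x)$ does not depend on $x_i$;
- for each $i\le L-2$, the word $x$ is a triangle if and only if $\Phi_i(x)$, $\Phi_{i+1}(x)$ and $\Phi_{i+2}(x)$ all hold.

**The host graph.** Take two complete binary trees of depth $D=a+(2k-1)b$, with roots $s$ and $t$. A root-to-leaf path in the $t$-tree reads the bits of $x_1,x_2,\dots,x_{2k}$ in this order. In the $s$-tree it reads them in the order $x_2,x_1,x_4,x_3,\dots,x_{2k},x_{2k-1}$. Join corresponding leaves by a path of length $\lambda$, called a *bridge*. This graph has maximum degree three and $n=\Theta(2^D\lambda)$ vertices.

A *prefix* is a tuple $p=(x_1,\dots,x_i)$ with $0\le i\le2k$, and we write $|p|=i$. It names a node $t_p$ of the $t$-tree. If $|p|$ is even, it also names a node $s_p$ of the $s$-tree. For $|p|=2j<2k$, the *port* $(p,z)$ is the node reached from $s_p$ by reading $x_{2j+2}=z$.

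**The dynamic graph.** Time is indexed by a *clock* $c=(c_2,\dots,c_L)\in X_2\times\dots\times X_L$. A prefix $p$ of length $i-1$ is *live* if
$$\Phi_i(p,*,c_{i+1},\dots,c_L)$$
holds, where the value of $*$ is irrelevant. At clock $c$:

1. the edge above $t_p$, for $|p|\ge1$, is present exactly when $p$ is live;
2. the edge above the port $(p,z)$, for $|p|=2j$, is present exactly when $z=c_{2j+2}$;
3. all other edges are present.

We query at every clock at which the empty prefix is live.

**Lemma 6.** *If there is a triangle, some query has distance at most $\lambda+2D$. Otherwise every query has distance at least $3^k\lambda$.*

*Proof.* Let $x$ be a triangle. At clock $(x_2,\dots,x_L)$ every prefix of $x$ is live. Both tree paths to the leaf $(x_1,\dots,x_{2k})$ are then present, which proves the first claim.

Now suppose there is no triangle, and fix a clock. For $|p|=2j$, let $G_p$ consist of the current subtrees at $s_p$ and $t_p$ and the bridges between them. We show by downward induction on $j$ that, for live $p$,
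$$\operatorname{dist}_{G_p}(s_p,t_p)\ge3^{k-j}\lambda .$$
For $j=k$, the graph $G_p$ is a bridge.

Let $j<k$, and take a simple path from $s_p$ to $t_p$ in $G_p$. Each child $G_{pyz}$ meets the rest of $G_p$ only in its two terminals. So if the path uses an edge of a child, it crosses that child from terminal to terminal. It must then also use the edge above $t_{pyz}$. Hence $pyz$ is live, and the crossing has length at least $3^{k-j-1}\lambda$.

Each crossing switches trees, so the number of crossings is odd. Suppose there is only one, through $G_{pyz}$. Before it, the path passes through the port $(p,z)$, so $z=c_{2j+2}$. After it, the path uses the edges above $t_{pyz}$ and $t_{py}$. Thus $p$, $py$ and $pyz$ are all live. This says that the word $(p,y,c_{2j+2},\dots,c_L)$ satisfies $\Phi_{2j+1}$, $\Phi_{2j+2}$ and $\Phi_{2j+3}$. It is then a triangle, a contradiction. So there are at least three crossings. ∎

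**Lemma 7.** *All clocks can be visited with at most $4k|X|/2^b$ updates and $|X|/2^a$ queries, starting from the graph of any clock of any instance.*

*Proof.* Advance the clock like an odometer, with $c_2$ changing fastest.

For $2\le i\le L$, reset the edges above all prefixes of length $i-1$ at the start and whenever $(c_{i+1},\dots,c_L)$ changes. The number of pairs of such a prefix and such a suffix is $|X|/|X_i|=|X|/2^b$.

For $0\le j<k$ and each prefix of length $2j$, switch the selected port at the start and whenever $(c_{2j+2},\dots,c_L)$ changes. This takes at most $2|X|/|X_{2j+1}|\le2|X|/2^b$ updates for each $j$.

Finally, there are $|X|/2^a$ clocks. ∎

### 2.2 Proofs of Theorem 1 and Corollary 2

We may assume that the input is tripartite with $N$ vertices per part, where $N$ is a power of two. We will choose $|X|\le N$. Cut part $g$ into blocks of size $|V_g|$. Process the $N^3/|X|$ triples of blocks one after another in the same dynamic graph. This takes $O(kN^3/2^b)$ updates and at most $N^3/2^a$ queries. The reduction generates them by adjacency lookups in time $\tilde O(N^3/2^b)$.

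Take $\lambda=\Theta(D)$ large enough that $\alpha(\lambda+2D)<3^k\lambda$. Run $O(\log N)$ copies of the algorithm and take medians. By Lemma 6, with high probability there is a triangle exactly when some answer is below $3^k\lambda$.

For Theorem 1, let $q'=\max(u,q)$ and define $\gamma>0$ by $(q'+\gamma)+(2k-1)(u+\gamma)=1$. Set
$$a=\lceil(q'+\gamma)\log_2 Y\rceil,\qquad b=\lceil(u+\gamma)\log_2Y\rceil .$$
Then $n=\Theta(Y\log Y)$. Let $Y$ be a small enough power of $N$ that $|X|\le N$ and preprocessing takes time $O(N^2)$. The total time is $\tilde O(N^3/Y^\gamma)$.

For an insertion-only algorithm with worst-case bounds, enumerate clocks depth first, fixing $c_L$ first. Insert each edge as soon as the suffix governing it in Lemma 7 is fixed. When backtracking, undo the algorithm's memory writes. The operation count is unchanged.

For a deletion-only algorithm, start from the host graph and proceed in the same way, deleting the edges above non-live prefixes. To select a port, delete the $b$ edges branching off the path from $s_p$ to it. The selected port is still the only one reachable from $s_p$ within the tree, which is all that Lemma 6 uses. The cost grows by a factor $O(\log N)$.

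For Corollary 2, take $k=\lceil\log_3(3\alpha(N))\rceil$, $\lambda=2D$ and $a=b=\lfloor(\log_2N)/(Ck)\rfloor$, for a large constant $C$. If $b=0$, exhaustive search already meets the bound. ∎

### 2.3 Two consequences

**Routing.** Add a permanent $s$–$t$ path of length $3^k\lambda$, so that a route always exists. The length of any maintained route is a distance estimate. So Theorem 1 and Corollary 2 apply to routing one demand with dilation within a factor $\alpha$ of optimal.

**Minimum-ratio cycles.** Add an edge $ts$ of gradient 1, and give every other edge gradient 0. The minimum ratio of gradient to length over oriented cycles is $-1/(1+\operatorname{dist}(s,t))$. So the same bounds, up to a factor 2 in stretch, apply to general fully dynamic minimum-ratio cycle data structures. This is the subproblem at the core of [CKLPPS22]. The bounds need not apply to the special update sequences that a flow algorithm generates.

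## 3. Every constant stretch is hard: proof of Theorem 3

We first convert Hypothesis A into a statement about distributions, by the usual minimax argument.

**Lemma 8.** *Assume A($\delta$) and fix $C,\gamma>0$. For all large $h$ there are a matrix $M$, a distribution $\mu$ on no-queries and a distribution $\nu$ on yes-queries with the following property. Every deterministic data structure of size $h^C$ and time $h^{1+\delta}/\log h$ satisfies $\Pr_\nu[\text{accept}]-\Pr_\mu[\text{accept}]<\gamma$.*

*Proof.* Take $M$ from the hypothesis with constant $C+2$, and call the data structures in the statement *tests*. Suppose no such $\mu,\nu$ exist. By the minimax theorem, there is a distribution on tests under which every yes-query is accepted with probability at least $\gamma$ more than every no-query.

There are $4^h$ queries. By Hoeffding's inequality, some list of $O(h)$ tests reproduces all acceptance probabilities to within $\gamma/4$. Store this list and a separating threshold. Running $O(1)$ random tests from the list, and undoing their writes, decides any query with error at most $1/3$. This contradicts the choice of $M$. ∎

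Suppose that an algorithm excluded by Theorem 3 exists. For a large parameter $Y$, let
$$h_j=\big\lceil Y^{(1+2/\delta)^{j-1}/\delta}\big\rceil,\qquad S_j=\prod_{i<j}h_i^2 .$$
Then $S_j=\Theta(Y^{(1+2/\delta)^{j-1}-1})$ and $h_j^\delta=\Theta(YS_j)$. Take $M_j,\mu_j,\nu_j$ from Lemma 8 at size $h_j$, with $\gamma=1/(6k)$ and $C$ sufficiently large.

**The graph.** A depth-$j$ gadget has two terminals and a vertex for each row and column of $M_j$. For each one-entry it has a depth-$(j+1)$ gadget, whose terminals are that row and that column. A depth-$(k+1)$ gadget is a path of constant length $\lambda$, where $\alpha(\lambda+2k)<3^k\lambda$. The whole graph is one depth-1 gadget with terminals $s,t$.

To *load* $(U,V)$ into a gadget, remove its previous load, then join its first terminal to $U$ and its second to $V$.

There are at most $S_j$ gadgets at depth $j$, and $n=O(S_{k+1})$. The assumption on $\varepsilon$ gives $n^\varepsilon=Y^{1-\Omega(1)}$, so
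$$S_jh_jn^\varepsilon=h_j^{1+\delta-\Omega(1)}.\tag{1}$$

A path across a gadget that holds a no-query crosses at least three children. So if all gadgets hold no-queries, the distance is at least $3^k\lambda$. Call an answer *short* if it is below $3^k\lambda$.

**The sequence.** A depth-$j$ *round* first loads independent samples from $\mu_j$ into all depth-$j$ gadgets. If $j=1$, it then asks for the distance. If $j>1$, it then performs $h_{j-1}h_j$ rounds of depth $j-1$. Since $h_{j-1}h_j=S_jh_j/(S_{j-1}h_{j-1})$, a depth-$j$ round has $O(S_jh_j)$ operations.

Let the experiment $H_0$ consist of enough depth-$k$ rounds to absorb preprocessing. Each contains $S_kh_k/(S_jh_j)$ rounds of depth $j$. A uniformly random depth-$j$ round therefore takes expected time $O(S_jh_jn^\varepsilon)$.

Choose a uniformly random depth-1 round. Call it, its answer and the rounds containing it *special*. Segment 1 is the special depth-1 round. For $j>1$, segment $j$ runs from the start of the special depth-$j$ round to the start of the special depth-$(j-1)$ round. By Markov's inequality, segment $j$ has a time budget $O(S_jh_jn^\varepsilon)$ that it exceeds in $H_0$ with probability at most $1/(6k)$.

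**The hybrids.** Obtain $H_j$ from $H_0$ by changing $j$ loads. In the special depth-1 round, draw the root's query from $\nu_1$ and choose a witness. In the special depth-2 round, draw the query of the child at that witness from $\nu_2$. Continue down to depth $j$. In $H_k$ the special distance is at most $\lambda+2k$.

Let $Z_j$ be the event that the special answer is short or one of segments $1,\dots,j$ exceeds its budget. Put $z_j=\Pr_{H_j}[Z_j]$. Then $z_0\le1/3$ and $z_k\ge2/3$, so $z_j-z_{j-1}\ge1/(3k)$ for some $j$.

Up to the end of segment $j$, the experiment $H_{j-1}$ is distributed as $H_0$. Hence $\Pr_{H_{j-1}}[Z_j]\le z_{j-1}+1/(6k)$, and
$$\Pr_{H_j}[Z_j]-\Pr_{H_{j-1}}[Z_j]\ge\gamma .$$

These two experiments differ only in whether one query comes from $\nu_j$ or $\mu_j$. Fix all other randomness, including the algorithm's coins, so that the gap is preserved. Store the algorithm's memory at the start of segment $j$, together with the remaining operations and coins.

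Given the missing query, we can decide $Z_j$ by simulating segments $j,\dots,1$, stopping if a budget is exceeded. This is a deterministic data structure of size $\operatorname{poly}(n)=\operatorname{poly}(h_j)$. By (1), its running time contradicts Lemma 8. ∎

## 4. Exponential stretch: proof of Theorem 4

In Section 3 the matrix sizes grow quickly because a whole round is spent on one unknown query. To use the same size at every depth, we must test many queries in each round. Many children are then short at once, and the gadget must keep its gap despite them.

Fix any planted distribution with $h$ large. Constants in $O(\cdot)$ may depend on $k$ and $\delta$. Set
$$r=\lceil256/\delta\rceil,\quad D=\lceil h^{32/r}\rceil,\quad N=D^r=\Theta(h^{32}),\quad p=D^{-2}=\Omega(h^{-\delta/4}),$$
$$K=\Big\lfloor\frac{N^4}{m\log h}\Big\rfloor,\qquad Q=DKm .$$

### 4.1 A gadget that tolerates many short edges

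A *butterfly* has layers $0,\dots,r$, each a copy of $[D]^r$. Vertices in layers $i-1$ and $i$ are adjacent if they agree outside digit $i$. Layer 0 contains the *inputs* and layer $r$ the *outputs*. Each input is joined to each output by a unique path of length $r$.

A gadget has terminals $s,t$, together with $N^3$ row butterflies and $N^3$ column butterflies. It has $E=2rN^4D=O(h^{129})$ butterfly edges, and $Q\le E=O(Q\log h)$.

The gadget holds $K$ independent matrices from the planted distribution. They are placed by independent uniform choices:

- each row picks a row butterfly, and each column picks a column butterfly;
- each one-entry picks an output of its row's butterfly and an output of its column's butterfly.

An entry is *installed* if no other entry picks either of its outputs. In that case an *entry edge* joins the two outputs. Entry edges form a matching. A given entry fails to be installed with probability at most $2(Km/N^4+h/N)=o(1)$.

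A *No-load* chooses one of the $K$ matrices $M$ uniformly and draws $(U,V)$ from $\mathrm{No}(M)$. For each row in $U$, it joins $s$ to a uniformly random input of that row's butterfly. It does the same for $V$ and $t$. A *Yes-load* uses $\mathrm{Yes}(M)$ instead.

The witness of a Yes-load determines two butterfly paths, from the inputs chosen for its row and column to its two outputs. If the witness is installed, these $2r$ edges form the load's *needle*. With three further edges they form an $s$–$t$ path.

A butterfly vertex lies on $N$ input–output paths, and a butterfly edge lies on $N/D$. Each such path is used by the needle with probability at most $1/(KmN)$. So, for all matrices and placements,
$$\Pr[\text{needle uses a given vertex}]\le D/Q,\qquad\Pr[\text{needle uses a given edge}]\le1/Q.\tag{2}$$

**Lemma 9.** *Take a random gadget carrying a No-load. Draw a fixed number $Z\le2pQ$ of independent Yes-loads, without attaching them. Let $\mathcal X$ contain each butterfly edge independently with probability $p$. With probability at least $1-p$, every $s$–$t$ path has at least $3r$ butterfly edges outside $\mathcal X$ and the $Z$ needles.*

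*Proof.* Let $M$ be the matrix chosen by the No-load. We first reveal everything except the placement of $M$ and the inputs chosen by loads on $M$.

*Step 1: the background has small balls.* Define a graph $B$ as if $M$ were absent. It contains all butterfly edges and all entry edges that would then be installed. Give cost 0 to these entry edges, to the resulting needles of loads on other matrices, and to $\mathcal X$. Give cost 1 to all other edges. Removing $M$ can only cause more of the other entries to be installed, and (2) holds for these needles too.

Fix the placement of the other matrices and contract the matching of entry edges. Call a needle or an edge of $\mathcal X$ a *piece*. Pieces have $O(1)$ vertices. They arise from independent trials, one for each Yes-load and one for each butterfly edge. By (2), the expected number of pieces containing a given contracted vertex is at most
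$$2(ZD/Q+2Dp)=O(1/D).$$
So, for constant $L$, the expected number of sequences of $L$ pieces from distinct trials, in which each piece after the first meets an earlier one, is $O(E\,D^{-(L-1)})$. For $L=5r+2$ this is $O(1/h)$.

Every connected union of at least $L$ pieces contains such a sequence. Thus, except with probability $O(1/h)$, all zero-cost components of $B$ have $O(1)$ vertices. Degrees are $O(D)$, so
$$\text{every ball in }B\text{ of radius }\rho\le3r\text{ has }O(D^\rho)\text{ vertices.}\tag{3}$$

The expected number of Yes-loads on $M$ is $Z/K\le2pDm\le h^2$. Except with probability $1/h$, there are at most $h^3$ of them. Fix revealed data satisfying this bound and (3).

*Step 2: the parts of $M$ are far apart.* Define the following *objects*:

- for each member of $U$ or $V$, the input chosen for it by the No-load;
- for each one-entry of $M$, its two outputs, together with the two butterfly paths of every Yes-load that has this entry as its witness.

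Call the members of objects *points*. There are $O(h^3)$ points. Each belongs to a row or column of $M$, which we call its *line*.

Let $x,y$ be points of different objects, and condition on the position of $x$. If they have the same line, $y$ is uniform among the $N$ vertices of one layer of one butterfly. Otherwise $y$ is uniform among $N^4$ vertices. By (3),
$$\Pr[\operatorname{dist}_B(x,y)<3r/4]=O(N^{-1/4})\quad\text{if the lines are equal,}$$
$$\Pr[\operatorname{dist}_B(x,y)<3r]=O(N^{-1})\quad\text{if the lines differ.}$$
There are $O(h^6)$ pairs, and $N\ge h^{32}$. So, except with probability $O(h^{-2})$, none of these events occurs.

*Step 3: every path is long.* Take a simple $s$–$t$ path and remove its two endpoints. Each entry edge of $M$, and each edge of a needle on $M$, joins two points of one object. All other edges lie in $B$.

The path therefore gives a sequence of objects, starting at an input of $U$ and ending at an input of $V$. Consecutive objects are distinct, and are joined by edge-disjoint subpaths in $B$, which we call *hops*. Every cost-1 edge of a hop is counted in the lemma.

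A hop between points on different lines costs at least $3r$. Suppose instead that every hop joins points on one line. The first of these lines is a row in $U$, and the last is a column in $V$. The lines of consecutive hops are equal or meet in a one-entry. Since $(U,V)$ is a no-query, every walk from $U$ to $V$ in the bipartite graph of $M$ has at least three edges. So there are at least four hops, each costing at least $3r/4$.

The total failure probability is $O(1/h)$, which is at most $p$ for large $h$. ∎

### 4.2 The update sequence

Start with one gadget at depth 1. For $j=1,\dots,k-1$, replace every butterfly edge of every depth-$j$ gadget by an independent gadget of depth $j+1$. Its terminals are the ends of the replaced edge. There are $E^{j-1}$ gadgets at depth $j$, and $n=O(h^{129k})$.

Time consists of $T$ *steps*, where $T\ge Q^k$ is a constant power of $Q$ large enough to absorb preprocessing. A depth-$j$ *round* is an aligned block of $Q^{j-1}$ steps. At its start, every depth-$j$ gadget has its load replaced. When several rounds start together, deeper gadgets go first. Every step ends with a distance query. The average number of operations per step is
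$$O\Big(c\sum_{j\le k}(E/Q)^{j-1}\Big)=c\operatorname{polylog}h.\tag{4}$$

A *slot* is a pair of a depth-$j$ gadget and a depth-$j$ round. We fill the slots as follows.

1. Draw an independent Yes-load for every gadget and every step.
2. The *tree* of a step contains the root gadget, the children on the root's needle for that step, the children on their needles, and so on to depth $k$. Number the positions of the complete $2r$-ary tree with $k$ levels as $1,\dots,J$, in breadth-first order. Positions below an uninstalled witness are missing. Note that $J=O(1)$.
3. Each step is independently *active* with probability $p$. An active step draws $\theta$ uniformly from $\{0,\dots,J\}$. For each gadget at a position at most $\theta$ in its tree, it *claims* that gadget's slot in the round containing the step.
4. A claimed slot gets the Yes-load of its earliest claimant. An unclaimed slot gets an independent No-load.

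Given all matrices and placements, the steps are independent. By (2), the tree of a step contains a given depth-$j$ gadget with probability at most $Q^{-(j-1)}$. So each slot has at most $p$ claims in expectation.

Fix a step. Call a depth-$j$ gadget *overloaded* if it has more than $2pQ$ claims during the current depth-$(j+1)$ round. The mean is at most $pQ$, so by Chernoff's bound this has probability at most $e^{-pQ/3}$. With probability $1-o(1)$, no gadget is overloaded.

**Lemma 10.** *Fix an active step. If $\theta=J$, the distance at that step is at most $2(2r)^k$ with probability $1-o(1)$. If $\theta=0$, it is at least $(3r)^k$ with probability $1-o(1)$.*

*Proof.* Let $\theta=J$. With probability $1-o(1)$, all witnesses in the tree are installed and no other step claims any of its slots. The needles then give a path of length at most $(2r)^k+3J\le2(2r)^k$.

Now let $\theta=0$. Call a depth-$j$ gadget *long* if the distance between its terminals, within the gadget, is currently at least $(3r)^{k-j+1}$. Regard the butterfly edges at depth $k$ as long gadgets of depth $k+1$. Call a gadget *bad* if all of the following hold:

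- it is not long;
- its current slot is unclaimed;
- neither it nor any descendant is overloaded.

Let $\mathcal F_j$ record which steps are active, their values of $\theta$, and all random choices in gadgets of depth less than $j$. This determines every claim at depth $j$. We show by downward induction that, given $\mathcal F_j$, the depth-$j$ gadgets are bad independently, each with probability at most $p$. Independence holds because distinct gadgets, with their descendants, use disjoint sets of the remaining random choices. At depth $k+1$ nothing is bad.

Take a depth-$j$ gadget that is unclaimed and not overloaded. It carries a No-load. Each of its currently claimed children lies on the needle of one of its at most $2pQ$ claims in the current depth-$(j+1)$ round. By induction, its bad children can be coupled to lie in a $p$-random set $\mathcal X$ that is independent of $\mathcal F_{j+1}$.

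If no descendant is overloaded, every child outside these needles and $\mathcal X$ is long. By Lemma 9, the gadget is therefore bad with probability at most $p$. This completes the induction.

When $\theta=0$ the root's slot is unclaimed. So the root is long with probability $1-o(1)$. ∎

### 4.3 From the dynamic algorithm to a batch solver

Suppose an algorithm has stretch $\alpha<\frac12(3/2)^k$ and time $O(n^\varepsilon)$ per operation, where $\varepsilon=\delta/(130k)$. Call an answer *short* if it is below $(3r)^k$.

Let $a_i$ be the probability of a short answer at a uniformly random step, given that the step is active with $\theta=i$. By Lemma 10, $a_0\le\frac13+o(1)$ and $a_J\ge\frac23-o(1)$. Choose $i$ with
$$a_i-a_{i-1}\ge\frac1{4J}.$$
Let $j$ be the depth of position $i$. We solve the task in Hypothesis B with $R=E^{j-1}$, indexing the given matrices $M_g$ by the depth-$j$ gadgets $g$.

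Choose a uniformly random depth-$j$ round $I$. Call a step of $I$ *undecided* if it is active and $\theta\in\{i-1,i\}$. Call an undecided step a *probe* if:

- position $i$ of its tree exists; and
- no other step would claim the slot at that position, even if all undecided steps had $\theta=i$.

An undecided step is a probe with probability $1-o(1)$. Distinct probes have distinct gadgets at position $i$.

The set of probes is determined without looking at choices of depth $j$ or more. It also does not depend on which of their two values the undecided steps take. These values are therefore independent fair coins. A probe's slot receives a Yes-load if $\theta=i$ and a No-load if $\theta=i-1$. No other load depends on this coin or on that load's witness, because the children of position $i$ have numbers greater than $i$.

**Preprocessing.** Sample enough of the experiment to determine the probes. In each probe's gadget $g$, put the given matrix $M_g$ at a uniformly random index. This index will be used for its load in round $I$. Sample everything else, except the probes' coins and loads. Run the dynamic algorithm until the depth-$j$ gadgets are about to be reloaded for $I$. Store its memory, the placements and the remaining operations of $I$. This takes polynomial space.

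**Answering the batch.** Load the given query for $M_g$ into each probe's gadget $g$, and run to the end of $I$. Guess "yes" for $g$ exactly when the answer at its probe step is short. For all other gadgets, guess at random.

The simulated run has exactly the distribution of Section 4.2. Since $I$ is uniform, (4) bounds the expected time by
$$Rc\,n^\varepsilon\operatorname{polylog}h\le Rch^\delta .$$

For an undecided step, the rule "short means $\theta=i$" is correct with probability $\frac12+\frac12(a_i-a_{i-1})$. Discarding the undecided steps that are not probes changes this advantage by $o(1)$. So the expected number of correct guesses exceeds $R/2$ by at least
$$Q^{j-1}\cdot\frac{2p}{J+1}\Big(\frac1{8J}-o(1)\Big)\ \ge\ \frac{Rp}{\operatorname{polylog}h}\ \ge\ Rh^{-\delta}.$$
This works for every planted distribution and all large $h$, contradicting B($\delta$). ∎

## 5. The offline algorithm: proof of Theorem 5

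Earlier offline algorithms lose a factor $\Theta(k)$ at each of $k$ sparsification levels. We arrange that an edge which suffers a large loss skips a corresponding number of later levels.

Let $\beta=\lceil T^{1/k}\rceil\ge2^k$ and $b=\beta\lceil1+\ln2T\rceil$. At most $2T$ vertices are ever mentioned.

**Lemma 11.** *Given a weighted graph $F$ on these vertices and a vertex set $A_0$, we can compute the following deterministically in time $\tilde O(\beta(|F|+|A_0|))$.*

1. *Sets $A_0\supseteq A_1\supseteq\cdots$ with $|A_{t+1}|\le|A_t|/\beta$, where $A_{t+1}=\emptyset$ if $|A_t|\le\beta$.*
2. *For each $t$, at most $b|A_t|$ edges of* tier $t$ *with both ends in $A_t$. The length $\ell(e)$ of each is the $F$-distance between its ends.*

*Any $x,y\in A_0$ that are connected in $F$ are joined by a path of these edges with*
$$\sum_e\frac{\ell(e)}{5^{\operatorname{tier}(e)+1}}\le\operatorname{dist}_F(x,y).$$

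*Proof.* Given $A_t$, list for each $x\in A_t$ its $b$ nearest members of $A_t$, or all reachable members if there are fewer. Join $x$ to its list by tier-$t$ edges. One run of Dijkstra's algorithm from all of $A_t$, settling each vertex for at most $b$ distinct sources, computes these lists in time $\tilde O(b(|F|+|A_t|))$.

Let $A_{t+1}$ be a greedy hitting set for the lists of size $b$. If there are no such lists, it is empty. Otherwise its size is at most $(|A_t|/b)(1+\ln|A_t|)\le|A_t|/\beta$.

We show by downward induction that $x,y\in A_t$ at finite distance $d$ are joined by a path whose displayed sum is at most $d/5^t$. If either is in the other's list, use the direct edge. Otherwise both lists have size $b$. They contain vertices $x',y'\in A_{t+1}$ within distance $d$ of $x$ and $y$ respectively. Then $\operatorname{dist}_F(x',y')\le3d$, and the resulting path has sum at most
$$\frac{2d}{5^{t+1}}+\frac{3d}{5^{t+1}}=\frac d{5^t}.\qquad∎$$

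**The recursion.** Pad the sequence to length $\beta^k\le2^kT$. Split it recursively into $\beta$ equal parts, so that an interval $I$ of depth $i$ has $\beta^{k-i}$ operations. Let $G_I$ consist of the edges present throughout $I$. Let $K_I$ be the set of vertices mentioned in $I$.

We compute a graph $H_I$ in which each edge has a length $\ell(e)$ and a *rank* between $i$ and $k$. Its *discounted length* is $\ell(e)/5^{\operatorname{rank}(e)}$. We maintain two invariants.

- **(I1)** Each edge of $H_I$ is at least as long as the $G_I$-distance between its ends.
- **(I2)** For $x,y\in K_I$, the discounted distance in $H_I$ is at most $\operatorname{dist}_{G_I}(x,y)$.

At the root both graphs are empty. To pass from $I$ at depth $i$ to a child $I'$:

1. Add the edges of $G_{I'}\setminus G_I$ to a copy of $H_I$, with rank $i$. Each is inserted or deleted during $I$, so there are at most $\beta^{k-i}$ of them and their ends lie in $K_I$.
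2. Let $F$ consist of all rank-$i$ edges. Let $A_0$ consist of $K_{I'}$ and the ends of all edges of higher rank.
3. Replace $F$ by the edges from Lemma 11, giving tier $t$ the rank $i+1+t$. The result is $H_{I'}$.

**The invariants.** Since $G_I\subseteq G_{I'}$, (I1) is preserved.

For (I2), take a shortest $G_{I'}$-path between two vertices of $K_{I'}$. It consists of new edges and of $G_I$-paths between vertices of $K_I$. So after step 1 there is a path between the same vertices whose discounted length is at most their $G_{I'}$-distance. Every maximal run of rank-$i$ edges on this path has both ends in $A_0$. Lemma 11 replaces each run without increasing its discounted length.

**Sizes.** We claim that $|A_0|\le2^{i+1}\beta^{k-i-1}$ when passing from depth $i$. Consider the edges of rank greater than $i$ that were created at an earlier depth $i'<i$. Their ends lie in that step's set $A_{i-i'}$, which by induction has size at most $2^{i'+1}\beta^{k-i-1}$. Summing over $i'$ and adding $|K_{I'}|\le2\beta^{k-i-1}$ proves the claim.

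A tier that receives rank $\rho$ therefore has at most $2^{i+1}\beta^{k-\rho}$ vertices. At rank $k$ this is at most $2^k\le\beta$, so the next tier is empty and no rank exceeds $k$. It also follows that $H_I$ has $O(b\,2^k\beta^{k-i})$ edges at depth $i$.

**Time and stretch.** Each of the $\beta^{i+1}$ intervals of depth $i+1$ costs $\tilde O(2^k\beta^{k-i+2})$. The total is $\tilde O(2^k\beta^{k+3})$, which is within the stated bound.

At a leaf $I$ containing a query, $G_I$ is the current graph. Return the undiscounted distance in $H_I$. By (I1) it is at least the true distance. By (I2) and the bound on ranks, it is at most $5^k$ times the true distance. ∎

## References

- **[ABF23]** A. Abboud, K. Bringmann, N. Fischer. Stronger 3-SUM lower bounds for approximate distance oracles via additive combinatorics. STOC 2023.
- **[ABKZ22]** A. Abboud, K. Bringmann, S. Khoury, O. Zamir. Hardness of approximation in P via short cycle removal. STOC 2022.
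- **[AFKLM24]** A. Abboud, N. Fischer, Z. Kelley, S. Lovett, R. Meka. New graph decompositions and combinatorial Boolean matrix multiplication algorithms. STOC 2024.
- **[AV14]** A. Abboud, V. Vassilevska Williams. Popular conjectures imply strong lower bounds for dynamic problems. FOCS 2014.
- **[AV26]** J. Alman, V. Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783.
- **[CGHPS20]** L. Chen, G. Goranci, M. Henzinger, R. Peng, T. Saranurak. Fast dynamic cuts, distances and effective resistances via vertex sparsifiers. FOCS 2020.
- **[Che18]** S. Chechik. Near-optimal approximate decremental all pairs shortest paths. FOCS 2018.
- **[CKLPPS22]** L. Chen, R. Kyng, Y. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.
- **[Epp94]** D. Eppstein. Offline algorithms for dynamic minimum spanning tree problems. J. Algorithms, 1994.
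- **[FGNS23]** S. Forster, G. Goranci, Y. Nazari, A. Skarlatos. Bootstrapping dynamic distance oracles. ESA 2023.
- **[Fis26]** N. Fischer. The hyperclique hypothesis is false. arXiv:2611.03880.
- **[FNP23]** S. Forster, Y. Nazari, M. Probst Gutenberg. Deterministic incremental APSP with polylogarithmic update time and stretch. STOC 2023.
- **[HKNS15]** M. Henzinger, S. Krinninger, D. Nanongkai, T. Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. STOC 2015.
- **[HLS24]** B. Haeupler, Y. Long, T. Saranurak. Dynamic deterministic constant-approximate distance oracles with $n^\epsilon$ worst-case update time. FOCS 2024.
- **[HP26]** B. Haeupler, A. Paramonov. Expander routing under adversarial deletions via temporal aggregation. arXiv:2611.03457.
- **[JX23]** C. Jin, Y. Xu. Removing additive structure in 3SUM-based reductions. STOC 2023.
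- **[KMP24]** R. Kyng, S. Meierhans, M. Probst Gutenberg. A dynamic shortest paths toolbox: low-congestion vertex sparsifiers and their applications. STOC 2024.
- **[KMR97]** D. Karger, R. Motwani, G. Ramkumar. On approximating the longest path in a graph. Algorithmica, 1997.
- **[LVW18]** A. Lincoln, V. Vassilevska Williams, R. Williams. Tight hardness for shortest cycles and paths in sparse graphs. SODA 2018.
- **[RTZ05]** L. Roditty, M. Thorup, U. Zwick. Deterministic constructions of approximate distance oracles and spanners. ICALP 2005.
- **[TZ05]** M. Thorup, U. Zwick. Approximate distance oracles. J. ACM, 2005.
- **[TZ06]** M. Thorup, U. Zwick. Spanners and emulators with sublinear distance errors. SODA 2006.
- **[VB81]** L. Valiant, G. Brebner. Universal schemes for parallel communication. STOC 1981.
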